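\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\op}{_{\mathrm{op}}}
\newcommand{\sr}{\mathtt{r}}

\title{The Optimal Lower-tail Exponent for Gaussian Maxima\\ with Application to Normed Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The maximum of $n$ independent standard Gaussian variables falls below a fraction $\delta$ of its mean with probability $\exp(-n^{1-\delta^2+o(1)})$, which is far smaller than concentration inequalities predict. We prove a dimension-free inequality that extends this rate to arbitrary Gaussian maxima, and to all convex Lipschitz functions of a standard Gaussian vector $G$. The role of $n$ is played by the stable rank of the expected Hessian, and the only other obstruction is the linear part of the function. The exponent $1-\delta^2$ cannot be improved. As an application, we show that after a linear change of variables, every norm on $\R^n$ satisfies
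$\P(\|G\|\leq\delta\,\E\|G\|)\leq\exp(-c_\e n^{1-(1+\e)\delta^2})$
whenever $\e>0$ and $(1+\e)\delta^2\leq1$. Thus the $\ell_\infty$ norm has the worst exponent among all norms, which settles a problem left open by Paouris, Tikhomirov and Valettas. The proof uses a stochastic localization process whose Hessian is held below a moving spectral barrier.
\end{abstract}

\section{Introduction}

One large coordinate makes the maximum of a Gaussian vector large, whereas all coordinates must be small for the maximum to be small. The lower tail is therefore often much lighter than the upper tail. For instance, if $\xi_1,\dots,\xi_N$ are independent standard Gaussian variables and $M_N(\xi)=\max_j\xi_j$, then for fixed $\delta\in(0,1)$,
\begin{equation}\label{eq:iid}
\P\big(M_N(\xi)\leq\delta\,\E M_N(\xi)\big)\ =\ \exp\big(-N^{1-\delta^2+o(1)}\big).
\end{equation}
This paper identifies a quantity that replaces $N$ in the upper bound when the variables have arbitrary dependence. We measure the level against the true mean, and we retain the exponent $1-\delta^2$.

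Let $G\sim\mathcal N(0,I_n)$, and let $f:\R^n\to\R$ be convex, Lipschitz and not affine. Gaussian maxima, centered or not, correspond to $f(x)=\max_j(z_j+\langle a_j,x\rangle)$. Define
\begin{equation}\label{eq:bAm}
b=\E[\nabla f(G)],\qquad A=\E[\nabla f(G)G^\top],\qquad m=\tr(A).
\end{equation}
Integration by parts identifies $A$ with the Gaussian mean of the distributional Hessian of $f$. Hence $A$ is symmetric and positive semidefinite, and $m>0$. If $f$ is positively homogeneous, as it is for a centered maximum, then $m=\E f(G)$ by Euler's identity. We also put
\begin{equation}\label{eq:V}
V_1=\|b\|_2^2,\qquad V_2=\tfrac12\|A\|_F^2,\qquad V_+=\var(f(G))-V_1.
\end{equation}
These are the variances of the linear part, the quadratic part, and the entire nonlinear part of the Hermite expansion of $f$. In particular, $0<V_2\leq V_+$.

\subsection{Background}

Gaussian concentration bounds the probability in \eqref{eq:iid} by a power of $N$. Paouris and Valettas~\cite{PV} showed that, for the lower tail of a convex function, the squared Lipschitz constant can be replaced by the variance:
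\begin{equation}\label{eq:PV}
\P\big(f(G)\leq\operatorname{med}(f(G))-t\big)\ \leq\ \exp\big(-ct^2/\var(f(G))\big).
\end{equation}
In the independent case this gives $\exp(-c_\delta\log^2N)$, which is still far from \eqref{eq:iid}.

Sharp bounds are available for some classes of covariance matrices. If the variables are standardized and their correlations are at most $\rho\in(0,1)$, Lopes and Yao~\cite{LY} proved that
\begin{equation}\label{eq:LY}
\P\big(M_N(\xi)\leq\delta\sqrt{2(1-\rho)\log N}\big)\ \leq\ N^{-(1-\rho)(1-\delta)^2/\rho+o(1)},
\end{equation}
and they found the exact logarithmic factor. Using restricted invertibility, they also gave a bound in terms of the stable rank of the correlation matrix. The levels in these results can lie well below the mean. Deviations from the mean itself were bounded by Ding, Eldan and Zhai~\cite{DEZ}, and a sharp form of their estimate is due to Chen~\cite{Chen}. These two bounds are polynomial in $N$.

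For norms, the subject is known as small ball probability; see~\cite{LO,KV} and the recent paper~\cite{Mourtada}. The work closest to ours is that of Paouris, Tikhomirov and Valettas~\cite{PTV}. They combined Ornstein--Uhlenbeck smoothing with hypercontractivity to obtain stretched exponential bounds. Their estimates involve the $L^1$ norms of partial derivatives in a fixed basis, and they have the form \eqref{eq:iid} when the norm is unconditional and suitably scaled, with a constant multiplying $\delta^2$. For general norms the power of the dimension is smaller.

\medskip
\noindent\textbf{Contributions.} Theorem~\ref{thm:main} says, roughly, that at the level $\delta m$ the variance in \eqref{eq:PV} can be replaced by
\[
V_1+V_2^{1-\delta^2}V_+^{\delta^2}.
\]
The gain can be very large. For independent variables, $V_1$ and $V_2$ are $N^{-1+o(1)}$, while $V_+$ is of order $1/\log N$. The theorem requires no symmetry, no choice of basis and no condition on correlations. It recovers the exponents in both \eqref{eq:iid} and \eqref{eq:LY}.

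The proof uses Eldan's stochastic localization~\cite{Eldan}, and it shares with~\cite{PTV} the idea of trading part of the mean for smoothness. Freezing some directions of a Gaussian walk is familiar from~\cite{LM}, and moving spectral barriers from~\cite{BSS}. Trace potentials were combined with the symmetry of a third-order tensor by Guan~\cite{Guan}. The matrix entropy inequality that we use follows from a theorem of Lieb~\cite{Lieb} and is of the type studied in~\cite{CT}. The new step is Lemma~\ref{lem:barrier}, which shows that the spectrum of the Hessian can be kept from growing appreciably faster than in the independent case.

\subsection{Applications}

\noindent\textbf{Lower tails of arbitrary norms.} Theorem~\ref{thm:norm} shows that every norm on $\R^n$, in a classical position, has a lower-tail exponent at least as large as that of $\ell_\infty^n$. The same holds for support functions of non-symmetric convex bodies.

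\medskip
\noindent\textbf{A one-sided Dvoretzky theorem.} Corollary~\ref{cor:dv} shows that such a norm is bounded below by the fraction $\delta$ of its mean on an entire random subspace of dimension $n^{1-\delta^2-o(1)}$.

\subsection{Notation}

The Frobenius and operator norms are $\|\cdot\|_F$ and $\|\cdot\|\op$, and $\preceq$ is the positive semidefinite order. Scalar functions act on symmetric matrices through their eigenvalues. The stable rank of $A$ is $\sr(A)=(\tr A)^2/\|A\|_F^2=m^2/(2V_2)$. Positive constants $c,C$ are universal unless a subscript indicates otherwise, and $\Phi$ is the standard normal distribution function. For $x,y>0$, let
\[
\omega(x,y)=\frac{\log x-\log y}{x-y}=\int_0^\infty\frac{du}{(x+u)(y+u)},
\]
with $\omega(x,x)=1/x$. This function is decreasing in each argument.

\section{Lower-tail bounds}\label{sec:main}

We begin by relating the parameters \eqref{eq:V} to a correlation matrix. Write $\xi\sim\mathcal N(0,R)$ as $\xi_j=\langle a_j,G\rangle$ with unit vectors $a_1,\dots,a_N$ that are not all equal. Let $J$ be chosen uniformly among the indices that attain $M_N(\xi)$, and set
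\[
q=\|R\|\op\max_j\P(J=j).
\]
If the law of $\xi$ is invariant under a transitive group of permutations, then $q=\|R\|\op/N$.

\begin{proposition}\label{prop:R}
For $f(x)=\max_j\langle a_j,x\rangle$, we have $V_1\leq q$, $V_2\leq2q\log(2N)$ and $\var(f(G))\leq1$. If $R_{ij}=\rho\in[0,1)$ for all $i\neq j$, then $V_1=\rho+(1-\rho)/N$ and $\sr(A)=N-1$.
\end{proposition}

\noindent The proposition and the following main theorem are proved in Section~\ref{sec:proof}.

\begin{theorem}\label{thm:main}
For each $\e\in(0,1)$ there is a constant $C_\e$ with the following property. For every $n$, every non-affine convex Lipschitz function $f$ on $\R^n$, every $\alpha\in(0,1]$ and every $t\geq0$,
\begin{equation}\label{eq:main}
\P\Big(f(G)\leq\E f(G)-m+(1-\e)\sqrt\alpha\,m-t\Big)\ \leq\ \exp\bigg(-\frac{t^2}{2V_1+C_\e\,\alpha\,V_2^{1-\alpha}V_+^{\alpha}}\bigg).
\end{equation}
The factor $1-\e$ cannot be replaced by any constant larger than $1$, even if $f$ is restricted to the $\ell_\infty$ norms.
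\end{theorem}

For homogeneous functions the bound has a simpler form.

\begin{corollary}\label{cor:hom}
Suppose in addition that $f$ is positively homogeneous, so that $m=\E f(G)$. Let $\e,\delta>0$ satisfy $\alpha:=(1+\e)\delta^2\leq1$. Then
\begin{equation}\label{eq:hom}
\P\big(f(G)\leq\delta m\big)\ \leq\ \exp\bigg(-c_\e\min\bigg\{\frac{\delta^2m^2}{V_1},\ \sr(A)^{1-\alpha}\Big(\frac{m^2}{\var(f(G))}\Big)^{\alpha}\bigg\}\bigg).
\end{equation}
If $f$ is even, then $V_1=0$ and the first term in the minimum is omitted.
\end{corollary}

\noindent To deduce this, define $\e'$ by $(1-2\e')\sqrt{1+\e}=1$, and apply \eqref{eq:main} with $\e'$ in place of $\e$ and with $t=\e'\sqrt\alpha\,m$.

\medskip
\noindent\textbf{Remarks.} Both powers in the second term of \eqref{eq:hom} are correct. Take $f(x)=\sum_{l\leq k}\max_{j\leq N}|x_{lj}|$. Then $V_1=0$, $\sr(A)=kN$ and $m^2/\var(f(G))\geq ck$, so the upper bound is $\exp(-c_\e kN^{1-\alpha})$. Requiring each of the $k$ maxima to be at most $\delta$ times its mean gives the lower bound $\exp(-kN^{1-\delta^2+o(1)})$.

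The coefficient of $V_1$ in \eqref{eq:main} is also correct. Suppose all correlations equal a fixed $\rho\in(0,1)$. By Proposition~\ref{prop:R}, the denominator in \eqref{eq:main} tends to $2\rho$ for each fixed $\alpha<1$, while $m^2\sim2(1-\rho)\log N$. Letting $\alpha\uparrow1$ and $\e\downarrow0$ after $N\to\infty$ gives the exponent in \eqref{eq:LY}, which is sharp by~\cite{LY}.

The proof gives $C_\e\leq\exp\exp(C/\e^2)$. The theorem therefore determines exponents, but it does not recover logarithmic factors such as the one in~\cite{LY}.

\medskip
\noindent\textbf{Bounds in terms of the correlation matrix.} Inserting Proposition~\ref{prop:R} into \eqref{eq:hom} gives the next result.

\begin{corollary}
If $q\log(2N)\leq1$ and $\alpha=(1+\e)\delta^2\leq1$, then
\[
\P\big(M_N(\xi)\leq\delta\,\E M_N(\xi)\big)\ \leq\ \exp\bigg(-\frac{c_\e\delta^2(\E M_N(\xi))^2}{(q\log(2N))^{1-\alpha}}\bigg).
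\]
\end{corollary}

\noindent For example, a stationary field on a group of order $N$, with $\|R\|\op\leq N^{1-\beta}$ for a fixed $\beta>0$, obeys the bound $\exp(-N^{\beta(1-\delta^2)-o(1)})$. The asymptotic value of its mean does not need to be known.

\section{Application to Normed Spaces}\label{sec:app}

\noindent\textbf{Preliminaries.} Let $K\subset\R^n$ be a compact convex set with non-empty interior, and let $h_K(x)=\max_{y\in K}\langle y,x\rangle$. Norms are exactly the functions $h_K$ with $K=-K$. We say that $K$ is in \emph{standard position} if the parameters \eqref{eq:bAm} of $f=h_K$ satisfy
\begin{equation}\label{eq:pos}
b=0\qquad\text{and}\qquad A=\frac mnI_n.
\end{equation}
Every $K$ has an affine image in standard position, and a linear one if $K=-K$. This is the minimal mean width position of Giannopoulos and Milman~\cite{GM}. Indeed, choose a volume-preserving linear image that minimizes $\E h_K(G)$. Differentiating $\E h_K(e^{uD}G)$ at $u=0$ gives $\tr(AD)=0$ for every symmetric $D$ with trace zero, so $A$ is scalar. A translation by $-b$ then gives \eqref{eq:p os} without changing $A$.

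\subsection{A brief review of dimension-dependent bounds}

For $\delta\leq1/2$, the paper~\cite{PTV} bounds $\P(\|G\|\leq\delta\,\E\|G\|)$ by $\exp(-cn^{1-C\delta^2})$ for $1$-unconditional norms in a suitable position. For general norms, it obtains a power of $n$ that approaches $1/4$ as $\delta\to0$. This leaves the problem of whether every norm can match $\ell_\infty^n$. The latter is in standard position by symmetry, with $m\sim\sqrt{2\log n}$, and for fixed $\delta\in(0,1)$ it satisfies
\begin{equation}\label{eq:cube}
\P(\|G\|_\infty\leq\delta m)\ =\ (2\Phi(\delta m)-1)^n\ =\ \exp\big(-n^{1-\delta^2+o(1)}\big).
\end{equation}

\subsection{The optimal exponent for every norm}

The next theorem removes unconditionality, covers every $\delta<1$, and replaces the constant $C$ by any number larger than $1$. It is proved in Section~\ref{sec:normproof}.

\begin{theorem}\label{thm:norm}
Let $K\subset\R^n$ be in standard position, and let $m=\E h_K(G)$.
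\begin{enumerate}
\item[(i)] If $\e,\delta>0$ and $(1+\e)\delta^2\leq1$, then
\[
\P\big(h_K(G)\leq\delta m\big)\ \leq\ \exp\big(-c_\e\,n^{1-(1+\e)\delta^2}\big).
\]
\item[(ii)] If $K=-K$, then $\P(h_K(G)\leq\delta m)\leq\big(9\delta\sqrt{\log(4n)}\big)^n$ for every $\delta>0$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remarks.} Part (i) and \eqref{eq:cube} show that for each $\delta\in(0,1)$,
\[
\sup_K\ \P\big(h_K(G)\leq\delta\,\E h_K(G)\big)\ =\ \exp\big(-n^{1-\delta^2+o(1)}\big),
\]
where the supremum is over all $K\subset\R^n$ in standard position. Part (i) is also uniform in $\delta$, and it reaches $e^{-cn}$ when $\delta$ is of order $1/\sqrt{\log n}$.

Part (ii) covers smaller values of $\delta$, where it matches $\ell_\infty^n$ up to the constant $9$. It amounts to the reverse Urysohn inequality with the factor $\sqrt{\log n}$. We understand that this inequality appears in recent preprints of Bizeul and of Paouris and Pathak, and we claim no priority for (ii). We include its short proof to complete the range of $\delta$.

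In the spirit of~\cite{KV}, part (i) has a geometric consequence.

\begin{corollary}\label{cor:dv}
Fix $\delta\in(0,1)$ and $\beta\in(0,1-\delta^2)$, and let $n\geq n_0(\delta,\beta)$. Let $K$ be in standard position, and let $\Xi$ be an $n\times k$ matrix with independent standard Gaussian entries, where $k\leq n^\beta$. With probability at least $1-2\exp(-n^\beta)$,
\[
h_K(\Xi x)\ \geq\ \delta m\|x\|_2\qquad\text{for all }x\in\R^k.
\]
\end{corollary}

Condition \eqref{eq:pos} often holds because of symmetry, and then \eqref{eq:hom} can be applied directly. Consider the Sherrington--Kirkpatrick ground state energy
$f(G)=\max_{\sigma\in\{\pm1\}^N}N^{-1/2}\sum_{i<j}G_{ij}\sigma_i\sigma_j$.
Sign changes and permutations of the spins force $b=0$ and $\sr(A)=\binom N2$. Since $m\geq cN$ and $\var(f(G))\leq N$, we obtain
$\P(f(G)\leq\delta m)\leq\exp(-c_\e N^{2-(1+\e)\delta^2})$ whenever $(1+\e)\delta^2\leq1$.

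\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We will construct a random affine minorant of $f$ whose slope is small and is well correlated with a standard Gaussian vector. Lemma~\ref{lem:transport} converts such a minorant into a lower-tail bound.

After dividing $f$ by $m$, we may assume that $m=1$. Define
\[
\eta=\e/3,\qquad\kappa=\eta^2/30,\qquad\ell=e^{1/\kappa}-1,\qquad S=(1-2\eta)\alpha,
\]
\[
\Lambda_0=\kappa^{-1}e^{\ell}V_2,\qquad L=\kappa^{-1}e^{\ell+2(\ell+1)/\eta}V_+,\qquad\gamma=\frac{\log(L/\Lambda_0)}{1-2\eta}.
\]
For $s\in[0,S]$, put
\[
\Lambda_s=\Lambda_0e^{\gamma s},\qquad\theta_s=e^{-\ell}\Lambda_s,\qquad\tau_s=1-\eta-s\in[\eta,1].
\]
The level $\Lambda_s$ is the barrier. Since $V_2\leq V_+$, we have $\gamma\geq2(\ell+1)/\eta\geq1$, and
\begin{equation}\label{eq:LambdaS}
\Lambda_s\ \leq\ \Lambda_S\ =\ \Lambda_0^{1-\alpha}L^\alpha\ \leq\ L.
\end{equation}
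It follows that
\begin{equation}\label{eq:margin}
\log(1+L/\theta_s)\ \leq\ 1+\ell+\gamma(\tau_s-\eta)\ \leq\ (1-\eta/2)\gamma\tau_s.
\end{equation}
Also, $\kappa L/V_+\geq e^{4/\eta}\geq2/\eta^3$, so
\begin{equation}\label{eq:VL}
2V_+/\eta^2\ \leq\ \kappa\eta L.
\end{equation}

\medskip
\noindent\textbf{The localization process.} For $x\in\R^n$ and a positive definite matrix $Q$, let
\[
F(x,Q)=\E f(x+Q^{1/2}G).
\]
This function is smooth, and it is convex in $x$. With $\nabla$ denoting differentiation in $x$, it solves the heat equation $\partial_QF=\frac12\nabla^2F$. On $\{Q\succeq\eta I_n\}$, each $x$-derivative of positive order is bounded, because $f$ is Lipschitz.

Let $\chi(u)=\min\{1,(2-u)_+\}$, and let $B$ be a standard Brownian motion in $\R^n$ that is independent of $G$. Starting from $X_0=0$ and $Q_0=I_n$, solve
\[
dX_s=P_s\,dB_s,\qquad dQ_s=-P_s^2\,ds,\qquad A_s=\nabla^2F(X_s,Q_s),\qquad P_s=\chi(A_s/\Lambda_s).
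\]
Thus $X_s$ moves at full speed in the eigendirections of $A_s$ below the barrier, and it does not move in those above twice the barrier. The coefficients are bounded and Lipschitz on $\{Q\succeq\eta I_n\}$. Since $0\preceq P_s\preceq I_n$, we have $Q_s\succeq(1-s)I_n\succeq2\eta I_n$. Hence there is a unique strong solution on $[0,S]$.

Let $g$ be continuous with polynomial growth, and put $\bar g(x,Q)=\E g(x+Q^{1/2}G)$. It\^o's formula and the heat equation show that $\bar g(X_s,Q_s)$ is a martingale with differential $\langle\nabla\bar g,P_s\,dB_s\rangle$. In particular,
\begin{equation}\label{eq:law}
X_s+Q_s^{1/2}G\ \sim\ \mathcal N(0,I_n).
\end{equation}
In the same way, $v_s=\nabla F(X_s,Q_s)$ and $A_s$ are bounded martingales, with $v_0=b$, $A_0=A$, and
\begin{equation}\label{eq:sde}
dv_s=A_sP_s\,dB_s,\qquad d(A_s)_{ij}=\sum_kT_{ijk}\,(P_s\,dB_s)_k.
\end{equation}
Here $T=\nabla^3F(X_s,Q_s)$ is symmetric in all three indices. Note that $\E\tr(A_s)=1$. Write $\lambda_1,\dots,\lambda_n$ for the eigenvalues of $A_s$, and let
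\[
\mu_s(u)=\sum_i\lambda_i\,1\{\lambda_i>u\}
\]
be the part of the trace above the level $u$.

\medskip
\noindent\textbf{Proof of the upper bound \eqref{eq:main}.} Let $Y=X_S+Q_S^{1/2}G$. By convexity, almost surely
\[
f(x)\ \geq\ f(Y)-\langle\nabla f(Y),Y\rangle+\langle\nabla f(Y),x\rangle\qquad\text{for all }x.
\]
Integrating over $G$ gives $f(x)\geq\zeta+\langle v_S,x\rangle$ for all $x$, where the random variable $\zeta$ has mean $\E f(G)-1$ by \eqref{eq:law}.

Lemma~\ref{lem:barrier} below states that $\int_0^S\E\mu_s(\Lambda_s)\,ds\leq\eta S$. For the standard Gaussian vector $Z=B_S/\sqrt S$, this and \eqref{eq:sde} give
\begin{align*}
\E\langle v_S,Z\rangle\ &=\ \frac1{\sqrt S}\int_0^S\E\tr(A_sP_s)\,ds\ \geq\ \frac1{\sqrt S}\int_0^S\big(1-\E\mu_s(\Lambda_s)\big)\,ds\\
&\geq\ (1-\eta)\sqrt S\ \geq\ (1-\e)\sqrt\alpha.
\end{align*}
On the other hand, $\|A_sP_s\|_F^2\leq2\Lambda_s\tr(A_s)$, so
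\[
\E\|v_S\|_2^2\ =\ V_1+\int_0^S\E\|A_sP_s\|_F^2\,ds\ \leq\ V_1+2S\Lambda_S.
\]
By \eqref{eq:LambdaS}, we have $4S\Lambda_S\leq C_\e\alpha V_2^{1-\alpha}V_+^\alpha$ with $C_\e=4\kappa^{-1}e^{\ell+2(\ell+1)/\eta}$. Lemma~\ref{lem:transport} now yields \eqref{eq:main}.

\medskip
\noindent\textbf{Proof of sharpness.} Suppose that \eqref{eq:main} held with some $a>1$ in place of $1-\e$. Choose $a'\in(1,a)$ and $\alpha$ so that $\delta:=a'\sqrt\alpha<1$. For $f=\|\cdot\|_\infty$, we have $V_1=0$, $V_2=m^2/(2n)$ and $V_+\leq1$. Taking $t=(a-a')\sqrt\alpha\,m$ would give $\P(f(G)\leq\delta m)\leq\exp(-n^{1-\alpha})$ for large $n$. This contradicts \eqref{eq:cube}, because $\alpha<\delta^2$.\qed

\begin{lemma}\label{lem:barrier}
The process above satisfies $\displaystyle\int_0^S\E\mu_s(\Lambda_s)\,ds\leq\eta S$.
\end{lemma}

\begin{proof}
All coordinates at time $s$ are taken in an eigenbasis of $A_s$. In this basis, $P_s$ is diagonal with entries $p_k=\chi(\lambda_k/\Lambda_s)$. For $u>0$, define
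\[
\phi_u(x)=\big(x\log(x/u)-x+u\big)\,1\{x>u\}.
\]
We average over $u$ using the measure
\[
\nu_s(du)=\frac{\kappa\,1\{\theta_s\leq u\leq\Lambda_s\}}{u\,(1+\log(\Lambda_s/u))}\,du,
\]
which has total mass $\kappa\log(1+\ell)=1$. The potential is
\[
U_s=\tr\varphi_s(A_s),\qquad\text{where}\quad\varphi_s(x)=\int\phi_u(x)\,\nu_s(du).
\]

We first record two bounds on it. Since $0\leq\phi_u(x)\leq x^2/(2u)$, we have $U_0\leq V_2/\theta_0=\kappa$. For $x>\Lambda_s$, we have $\varphi_s(x)\geq x\int(\log(\Lambda_s/u)-1)\,\nu_s(du)=x(\kappa\ell-2)\geq x$. Thus
\begin{equation}\label{eq:U}
U_0\leq\kappa\qquad\text{and}\qquad U_s\geq\mu_s(\Lambda_s).
\end{equation}

The derivative $\varphi_s''(x)=\nu_s((0,x))/x$ is bounded and jointly continuous in $(s,x)$. Because $\nu_s$ is the dilation of $\nu_0$ by $e^{\gamma s}$, we also have $\partial_s\varphi_s(x)=-\gamma\int(x-u)_+\,\nu_s(du)$. It\^o's formula therefore applies, and its stochastic integral has bounded coefficients. By \eqref{eq:sde} and the trace formula \eqref{eq:DK}, the drift of $U_s$ is $\mathrm I_s+\mathrm{II}_s+\mathrm{III}_s$, where
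\begin{align*}
\mathrm I_s&=-\gamma\int\sum_i(\lambda_i-u)_+\,\nu_s(du),\\
\mathrm{II}_s&=\int\frac12\sum_{i,j:\,\lambda_i,\lambda_j>u}\ \sum_kp_k^2\,T_{ijk}^2\,\omega(\lambda_i,\lambda_j)\,\nu_s(du),\\
\mathrm{III}_s&=\sum_{i,j:\,\lambda_i>\lambda_j}\ \sum_kp_k^2\,T_{ijk}^2\,w_s(\lambda_i,\lambda_j),\qquad w_s(x,y)=\frac1{x-y}\int_y^x\log(x/u)\,\nu_s(du).
\end{align*}
Indeed, $\phi_u'(x)=(\log(x/u))_+$. The term $\mathrm{II}_s$ comes from pairs of eigenvalues that both exceed $u$, and $\mathrm{III}_s$ comes from pairs on opposite sides of $u$. To bound these terms we use Lemma~\ref{lem:fisher} below, whose proof does not depend on the present lemma.

\medskip
\noindent\textbf{The terms $\mathrm I_s$ and $\mathrm{II}_s$.} Since $u\,\nu_s(du)\leq\kappa\,du$,
\[
\mathrm I_s\ \leq\ -\gamma\int\mu_s(u)\,\nu_s(du)+\kappa\gamma\tr(A_s).
\]
Using $p_k^2\leq1$ and \eqref{eq:block}, we also have
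\[
\E\,\mathrm{II}_s\ \leq\ (1-\eta/2)\gamma\int\E\mu_s(u)\,\nu_s(du)+\kappa.
\]
Now $\gamma\geq1$, and $\mu_s(u)\geq\mu_s(\Lambda_s)$ on the support of $\nu_s$. Hence
\begin{equation}\label{eq:I+II}
\E[\mathrm I_s+\mathrm{II}_s]\ \leq\ -\tfrac12\eta\gamma\,\E\mu_s(\Lambda_s)+2\kappa\gamma.
\end{equation}

\medskip
\noindent\textbf{The term $\mathrm{III}_s$.} This step uses the freezing of directions and the symmetry of $T$. Put $\omega_s(x,y)=\omega(x+\theta_s,y+\theta_s)$. We claim that for $x>y\geq0$ and $0\leq z\leq2\Lambda_s$,
\begin{equation}\label{eq:cross}
w_s(x,y)\ \leq\ 2\kappa\,\omega_s(x,y)+4\kappa\,\omega_s(y,z).
\end{equation}
We may assume that $y<\Lambda_s$, as the left side vanishes otherwise. On the support of $\nu_s$, we have $1/u\leq2/(u+\theta_s)$. If $x\leq e\Lambda_s$, then $\log(x/u)\leq1+\log(\Lambda_s/u)$, and so
\[
w_s(x,y)\ \leq\ \frac{2\kappa}{x-y}\int_y^x\frac{du}{u+\theta_s}\ =\ 2\kappa\,\omega_s(x,y).
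\]
If $x>e\Lambda_s$, then $\log(x/u)\leq\log(x/\Lambda_s)(1+\log(\Lambda_s/u))$ for $u\leq\Lambda_s$, and so
\[
w_s(x,y)\ \leq\ \frac{2\kappa\log(x/\Lambda_s)}{x-\Lambda_s}\int_y^{\Lambda_s}\frac{du}{u+\theta_s}\ \leq\ \frac{2\kappa}{\Lambda_s}\int_y^{2\Lambda_s}\frac{du}{u+\theta_s}\ \leq\ 4\kappa\,\omega_s(y,2\Lambda_s).
\]
Since $\omega_s(y,\cdot)$ is decreasing, this proves \eqref{eq:cross}.

An index $k$ contributes to $\mathrm{III}_s$ only if $\lambda_k\leq2\Lambda_s$. We may therefore apply \eqref{eq:cross} with $(x,y,z)=(\lambda_i,\lambda_j,\lambda_k)$. Using $T_{ijk}=T_{jki}$ and then \eqref{eq:total}, we get
\begin{equation}\label{eq:III}
\E\,\mathrm{III}_s\ \leq\ 6\kappa\,\E\sum_{i,j,k}T_{ijk}^2\,\omega_s(\lambda_i,\lambda_j)\ \leq\ 12\kappa\gamma.
\end{equation}

\medskip
\noindent\textbf{Integration in time.} Combining \eqref{eq:U}, \eqref{eq:I+II} and \eqref{eq:III} gives, for all $s\leq S$,
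\[
\E\mu_s(\Lambda_s)+\frac{\eta\gamma}2\int_0^s\E\mu_r(\Lambda_r)\,dr\ \leq\ \kappa+14\kappa\gamma s.
\]
If $\gamma S\geq1$, the case $s=S$ bounds the integral by $30\kappa S/\eta=\eta S$. If $\gamma S<1$, then $\E\mu_s(\Lambda_s)\leq15\kappa\leq\eta$ for every $s\leq S$, which gives the same conclusion.
\end{proof}

\begin{lemma}\label{lem:fisher}
Fix $s\in[0,S]$ and $u\geq\theta_s$. In an eigenbasis of $A_s$,
\begin{align}
\frac12\,\E\sum_{i,j:\,\lambda_i,\lambda_j>u}\ \sum_kT_{ijk}^2\,\omega(\lambda_i,\lambda_j)\ &\leq\ (1-\eta/2)\gamma\,\E\mu_s(u)+\kappa,\label{eq:block}\\
\E\sum_{i,j,k}T_{ijk}^2\,\omega(\lambda_i+\theta_s,\lambda_j+\theta_s)\ &\leq\ 2\gamma.\label{eq:total}
\end{align}
\end{lemma}

\begin{proof}
Let $W\sim\mathcal N(0,\tau_sI_n)$ be independent of everything else, and write $\E_W$ for integration over $W$ alone. Since $Q':=Q_s-\tau_sI_n\succeq\eta I_n$, we may define
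\[
H=\nabla^2F(X_s+W,Q').
\]
Viewed as a function of $W$, this positive semidefinite matrix satisfies $\E_WH=A_s$ and $\E_W\partial_kH_{ij}=T_{ijk}$.

We first bound its second moment. Put $\tilde f(x)=f(x)-\langle b,x\rangle$. For $Q\succeq\eta I_n$, integration by parts gives
\[
Q^{1/2}\nabla^2F(x,Q)Q^{1/2}=\E\big[\tilde f(x+Q^{1/2}G)(GG^\top-I_n)\big].
\]
By Bessel's inequality, $\eta^2\|\nabla^2F(x,Q)\|_F^2\leq2\var(\tilde f(x+Q^{1/2}G))$. The vector $X_s+W+(Q')^{1/2}G$ is standard Gaussian by \eqref{eq:law}. The law of total variance and \eqref{eq:VL} therefore give
\begin{equation}\label{eq:H2}
\E\|H\|_F^2\ \leq\ 2V_+/\eta^2\ \leq\ \kappa\eta L.
\end{equation}

To prove \eqref{eq:block}, condition on $(X_s,Q_s)$. Let $H'$ and $A'$ be the compressions of $H$ and $A_s$ to the span of the eigenvectors of $A_s$ with eigenvalues above $u$. Then $\E_WH'=A'$ and $\tr(A')=\mu_s(u)$. Since $x\log x\leq x\log L+x^2/L$, we have
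\[
\E_W\tr(H'\log H')\leq\mu_s(u)\log L+\frac{\E_W\|H\|_F^2}L,
\qquad
\tr(A'\log A')\geq\mu_s(u)\log u.
\]
Lemma~\ref{lem:entropy} applied to $H'$, together with \eqref{eq:H2}, bounds the left side of \eqref{eq:block} by
\[
\tau_s^{-1}\big(\log(L/u)\,\E\mu_s(u)+\kappa\eta\big).
\]
Now use \eqref{eq:margin} and $\tau_s\geq\eta$.

To prove \eqref{eq:total}, let $\psi(x)=(x+\theta_s)\log(1+x/\theta_s)-x$. This differs from $(x+\theta_s)\log(x+\theta_s)$ by an affine function, and $0\leq\psi(x)\leq x\log(1+x/\theta_s)$ for $x\geq0$. Lemma~\ref{lem:entropy} applied to $H+\theta_sI_n$ bounds the left side of \eqref{eq:total} by
\[
\frac2{\tau_s}\,\E\big[\tr\psi(H)-\tr\psi(A_s)\big]\ \leq\ \frac2{\tau_s}\,\E\tr\big[H\log(I_n+H/\theta_s)\big]\ \leq\ \frac2{\tau_s}\log\Big(1+\frac{\E\|H\|_F^2}{\theta_s}\Big).
\]
The last step is Jensen's inequality for the measure $g\mapsto\E\tr[Hg(H)]$, whose mass is $\E\tr(H)=1$. The bounds \eqref{eq:H2} and \eqref{eq:margin} finish the proof.
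\end{proof}

\medskip
\noindent\textbf{Proof of Proposition~\ref{prop:R}.} Almost surely, $\nabla f(G)=a_J$. The Gaussian Poincar\'e inequality then gives $\var(f(G))\leq1$. The matrix $\Sigma=\E[a_Ja_J^\top]$ satisfies $bb^\top\preceq\Sigma\preceq qI_n$, so $V_1\leq q$. Write $Aa_j=\|Aa_j\|_2\,u_j$ with $u_j$ a unit vector. Since $\E\exp(G_1^2/4)=\sqrt2$, Jensen's inequality gives $\E\max_j\langle u_j,G\rangle^2\leq4\log(2N)$. By the Cauchy--Schwarz inequality,
\[
\|A\|_F^2\ =\ \E\langle Aa_J,G\rangle\ \leq\ \sqrt{4\log(2N)\tr(A^2\Sigma)}\ \leq\ \|A\|_F\sqrt{4q\log(2N)},
\]
which bounds $V_2$.

In the equicorrelated case, take the $a_j$ to be the columns of $R^{1/2}$. Then $b=R^{1/2}\mathbf1/N$, which gives the value of $V_1$. The function $f$ is invariant under permutations and affine in the direction $\mathbf1$. Hence $A$ is a multiple of $I_N-\mathbf1\mathbf1^\top/N$.\qed

\section{Proof of Theorem~\ref{thm:norm}}\label{sec:normproof}

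Scale $K$ so that $m=1$, and let $f=h_K$. Since $\nabla f$ takes values in $K$, we have $0=b\in K$. Each $y\in K$ then satisfies $1\geq\E\langle y,G\rangle_+=\|y\|_2/\sqrt{2\pi}$. Thus $f$ is $\sqrt{2\pi}$-Lipschitz.

\subsection{Proof of part (i) and Corollary~\ref{cor:dv}}

We have $V_1=0$, $\sr(A)=n$ and $\var(f(G))\leq2\pi$, so part (i) follows from \eqref{eq:hom}.

For the corollary, choose $\delta'>\delta$ and $\e>0$ such that $\beta':=1-(1+\e)\delta'^2>\beta$. The unit sphere of $\R^k$ has a $1/n$-net with at most $(3n)^k$ points. By part (i), $f(\Xi x)>\delta'$ at every point of the net, except with probability at most $(3n)^k\exp(-c_\e n^{\beta'})$. Also, $\|\Xi\|\op\leq3\sqrt n$ except with probability at most $e^{-n/2}$. When both events hold, $f(\Xi x)\geq\delta'-3\sqrt{2\pi/n}$ on the whole sphere. This proves the corollary for large $n$.\qed

\subsection{Proof of part (ii)}

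No directions are frozen in this argument. Fix $\sigma\in(0,1/4)$, and for $s\leq1/4$ put
\[
\bar H_s=\nabla^2F(B_s,(1-s)I_n)+\sigma I_n,\qquad y(s)=\E\tr\log(4\bar H_s^{-1}).
\]
Then $\bar H_s=\E_WH$, where $H=\nabla^2F(B_s+W,I_n/2)+\sigma I_n$ and $W\sim\mathcal N(0,(\frac12-s)I_n)$. Integration by parts gives $\|\nabla^2F(x,I_n/2)\|\op\leq\sqrt2\sqrt{2\pi}$, so $H\preceq4I_n$.

The matrix $\tilde H=\bar H_s^{-1/2}H\bar H_s^{-1/2}$ satisfies $\E_W\tilde H=I_n$ and $\tilde H\preceq4\bar H_s^{-1}$. Operator monotonicity of the logarithm gives $\E_W\tr(\tilde H\log\tilde H)\leq\tr\log(4\bar H_s^{-1})$. Let $D_k=\E_W\partial_kH$. It\^o's formula, followed by Lemma~\ref{lem:entropy} for $\tilde H$, shows that
\[
y'(s)\ =\ \frac12\,\E\sum_k\big\|\bar H_s^{-1/2}D_k\bar H_s^{-1/2}\big\|_F^2\ \leq\ \frac{y(s)}{1/2-s}.
\]
Since $y(0)\leq n\log(4n)$, at $s=1/(4\log(4n))$ we have $y(s)\leq y(0)/(1-2s)\leq n\log(4n)+n$. Letting $\sigma\downarrow0$ gives
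\[
\E\log\det\nabla^2F(B_s,(1-s)I_n)\ \geq\ -n\log(en).
\]

The map $\nabla F(\cdot,(1-s)I_n)$ takes values in $K$, and it is injective on the set where the Hessian is positive definite. Let $g_s$ be the density of $B_s$. A change of variables and Jensen's inequality give
\[
\vol(K)\ \geq\ \E\bigg[\frac{\det\nabla^2F(B_s,(1-s)I_n)}{g_s(B_s)}\bigg]\ \geq\ \frac{(2\pi es)^{n/2}}{(en)^n}.
\]
For $K=-K$, the Blaschke--Santal\'o inequality bounds $\vol(K)\vol(\{f\leq1\})$ by the squared volume of the Euclidean unit ball, which is at most $(2\pi e/n)^n$. Consequently,
\[
\P(f(G)\leq\delta)\ \leq\ (2\pi)^{-n/2}\delta^n\vol(\{f\leq1\})\ \leq\ \big(e^{3/2}\delta/\sqrt s\big)^n\ \leq\ \big(9\delta\sqrt{\log(4n)}\big)^n.
\]
This proves part (ii).\qed

\subsection{Background results}

The facts below are known. We derive the two lemmas in the forms used above.

\begin{lemma}\label{lem:transport}
Let $\zeta$ be an integrable random variable, $v$ a square-integrable random vector, and $Z$ a standard Gaussian vector, with arbitrary joint distribution. Suppose that almost surely $f(x)\geq\zeta+\langle v,x\rangle$ for all $x$. Then for $t\geq0$,
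\[
\P\big(f(G)\leq\E[\zeta+\langle v,Z\rangle]-t\big)\ \leq\ \exp\big(-t^2/(2\,\E\|v\|_2^2)\big).
\]
\end{lemma}

\begin{proof}
Let $E$ be the sublevel set of $f$ in question. We may assume that $p=\P(G\in E)>0$. Let $Z'$ be the point of $E$ nearest to $Z$. Talagrand's inequality~\cite{Tal} says that the squared quadratic transportation distance from any probability measure to $\mathcal N(0,I_n)$ is at most twice its relative entropy. Applied to the law of $G$ conditioned on $E$, it gives $\E\|Z-Z'\|_2^2\leq2\log(1/p)$. Since $\zeta+\langle v,Z'\rangle\leq f(Z')$, we obtain
\[
t\ \leq\ \E\langle v,Z-Z'\rangle\ \leq\ \big(2\log(1/p)\,\E\|v\|_2^2\big)^{1/2}.\qedhere
\]
\end{proof}

Next, let $\varphi$ be twice continuously differentiable, and let $H$ and $D$ be symmetric matrices. The Daleckii--Krein formula~\cite[Section V.3]{Bhatia} gives, in an eigenbasis of $H$ with eigenvalues $\lambda_i$,
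\begin{equation}\label{eq:DK}
\frac{d^2}{dr^2}\tr\varphi(H+rD)\Big|_{r=0}\ =\ \sum_{i,j}\frac{\varphi'(\lambda_i)-\varphi'(\lambda_j)}{\lambda_i-\lambda_j}\,D_{ij}^2,
\end{equation}
where the quotient means $\varphi''(\lambda_i)$ if $\lambda_i=\lambda_j$. For $\varphi(x)=x\log x$ and positive definite $H$, this equals
\[
\mathcal I(H,D)=\sum_{i,j}\omega(\lambda_i,\lambda_j)D_{ij}^2=\int_0^\infty\tr\big[D(H+uI)^{-1}D(H+uI)^{-1}\big]\,du.
\]
Lieb~\cite[Theorem 3]{Lieb} proved that $\mathcal I$ is jointly convex in $(H,D)$.

\begin{lemma}\label{lem:entropy}
Let $H$ be a smooth map from $\R^n$ to the positive semidefinite matrices of a fixed size, and suppose that $H$ and its first derivatives are bounded. Let $W\sim\mathcal N(0,\tau I_n)$, and suppose that $\bar H=\E H(W)$ is positive definite. Then
\[
\frac\tau2\sum_{k=1}^n\mathcal I\big(\bar H,\E\partial_kH(W)\big)\ \leq\ \E\tr\big[H(W)\log H(W)\big]-\tr(\bar H\log\bar H).
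\]
\end{lemma}

\begin{proof}
By continuity, it suffices to treat the case $H\succeq\sigma I$ for some $\sigma>0$. Realize $W$ as $B_\tau$ for a Brownian motion $B$, and define the martingales $H_r=\E[H(B_\tau)\,|\,B_r]$ and $D_{k,r}=\E[\partial_kH(B_\tau)\,|\,B_r]$. They satisfy $dH_r=\sum_kD_{k,r}\,dB_{k,r}$. By It\^o's formula, the right side of the inequality equals $\frac12\int_0^\tau\sum_k\E\,\mathcal I(H_r,D_{k,r})\,dr$. The joint convexity of $\mathcal I$ and Jensen's inequality give the result.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BSS} J.~Batson, D.~A. Spielman and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.} 41 (2012).
\bibitem{Bhatia} R.~Bhatia. \emph{Matrix Analysis}. Springer, 1997.
\bibitem{CT} R.~Y. Chen and J.~A. Tropp. Subadditivity of matrix $\varphi$-entropy and concentration of random matrices. \emph{Electron. J. Probab.} 19 (2014).
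\bibitem{Chen} Y.~Chen. Gaussian convexity principles for sharp moderate deviations of Gaussian maxima and critical SK free energy variance. arXiv:2607.21392 (2026).
\bibitem{DEZ} J.~Ding, R.~Eldan and A.~Zhai. On multiple peaks and moderate deviations for the supremum of a Gaussian field. \emph{Ann. Probab.} 43 (2015).
\bibitem{Eldan} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem{GM} A.~A. Giannopoulos and V.~D. Milman. Extremal problems and isotropic positions of convex bodies. \emph{Israel J. Math.} 117 (2000).
\bibitem{Guan} Q.~Guan. A note on Bourgain's slicing problem. arXiv:2412.09075 (2024).
\bibitem{KV} B.~Klartag and R.~Vershynin. Small ball probability and Dvoretzky's theorem. \emph{Israel J. Math.} 157 (2007).
\bibitem{LO} R.~Lata{\l}a and K.~Oleszkiewicz. Small ball probability estimates in terms of width. \emph{Studia Math.} 169 (2005).
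\bibitem{Lieb} E.~H. Lieb. Convex trace functions and the Wigner--Yanase--Dyson conjecture. \emph{Adv. Math.} 11 (1973).
\bibitem{LY} M.~E. Lopes and J.~Yao. A sharp lower-tail bound for Gaussian maxima with application to bootstrap methods in high dimensions. arXiv:1809.08539.
\bibitem{LM} S.~Lovett and R.~Meka. Constructive discrepancy minimization by walking on the edges. \emph{SIAM J. Comput.} 44 (2015).
\bibitem{Mourtada} J.~Mourtada. Quantitative characterization of Gaussian small ball probabilities. arXiv:2611.17071 (2026).
\bibitem{PTV} G.~Paouris, K.~Tikhomirov and P.~Valettas. Hypercontractivity and lower deviation estimates in normed spaces. \emph{Ann. Probab.} 50 (2022).
\bibitem{PV} G.~Paouris and P.~Valettas. A Gaussian small deviation inequality for convex functions. \emph{Ann. Probab.} 46 (2018).
\bibitem{Tal} M.~Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6 (1996).
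\end{thebibliography}

\end{document}
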